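\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Ann}{\mathcal A}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\step}[1]{\smallskip\par\noindent\textbf{#1}:\ }
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}

\title[Scalar curvature rigidity of small spherical domains]{Scalar curvature rigidity of small spherical domains by stretching the lapse of a suitable foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}

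\begin{document}

\begin{abstract}
In 1995, Min-Oo conjectured that the round hemisphere is determined by its boundary data and the bound $R\ge n(n-1)$ on the scalar curvature. Brendle-Marques-Neves disproved this, while Brendle-Marques showed that smaller balls of the sphere are rigid among metrics which are $C^2$-close to the round one. In this work, we prove that all sufficiently small domains of the sphere are rigid among \emph{all} compact Riemannian manifolds. This holds in every dimension $n\ge3$ and needs no closeness, volume, spin, or other topological assumption. As an application, we obtain a positive mass theorem for small round bodies in the presence of a positive cosmological constant. The proof builds on Nerz's method of replacing a hyperbolic end by a Euclidean one: we stretch the lapse function of a foliation to replace the spherical surroundings of the domain by flat ones.
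\end{abstract}
\maketitle

\section{Introduction}
In 1995, Min-Oo conjectured that a compact Riemannian $n$-manifold with scalar curvature at least $n(n-1)$ is the round hemisphere if its boundary is a totally geodesic unit sphere, see \cite{MO98}. This was meant to be the spherical version of the positive mass theorem. The latter implies that a Euclidean ball is the only manifold of non-negative scalar curvature with its boundary metric and mean curvature, \cite{Mia02,ST02}, and there is an analogous rigidity of the hyperbolic space, \cite{MO89,ACG08}. The underlying positive mass theorems have by now been proven in all dimensions, \cite{SY22,BW26,HKLZ26}. The spherical version, however, is false for every $n\ge3$, as Brendle-Marques-Neves showed in 2011, \cite{BMN11}. Their metrics are round near the equator, so balls of radius slightly below $\frac\pi2$ are not rigid either.

This left open whether \emph{any} ball of the sphere is rigid. The positive results so far restrict the competing metric. Brendle-Marques proved rigidity of balls of radius $\delta$ with $\cos\delta\ge2/\sqrt{n+3}$ among metrics which are sufficiently $C^2$-close to the round one, \cite{BM11}. Within the same perturbative class, Cox-Miao-Tam enlarged the radius and Qing-Yuan treated small balls in static spaces, \cite{CMT13,QY16}. The non-perturbative results assume, for example, that the metric is conformal to the round one, \cite{HW06}, that it has a lower Ricci bound, \cite{HW09}, that its boundary is isoperimetric in the double, \cite{Eic09}, or that it dominates the round metric, \cite{Lla98,Lot21}. See also \cite{ABM26} for recent work on notions of mass for a positive cosmological constant. We know of no radius and no dimension $n\ge3$ for which rigidity has been proven without an additional assumption. In this article, we prove it in every dimension for all sufficiently small domains.\smallskip

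Our starting point is a construction by Nerz, \cite[Sect.~7]{Ner17}. Given the foliation of an asymptotically hyperbolic end by surfaces of constant mean curvature (CMC), he keeps the metric of each leaf and multiplies the lapse function by a function of the mean curvature radius. The new end is asymptotically Euclidean, and it has non-negative scalar curvature if the old one had $R\ge-6$. Euclidean theorems can then be applied to it.

We use this idea to pass from the sphere to the Euclidean space, which requires two changes. First, there is no CMC-foliation of an arbitrary compact manifold. We instead use the level sets of a solution of the minimal surface equation, and we read off the radius from its flux density. Second, the literal spherical analog of Nerz's construction \emph{shrinks} the lapse, and this decreases the scalar curvature. We therefore place the center of the foliation outside of the domain and aim at a metric which is only conformally flat.

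Several other ingredients are borrowed as well. Removing a divergence from the scalar curvature of a stretched metric by a conformal change goes back to Schoen-Yau's work on the Jang equation, \cite{SY81}. Closing up a flat collar to a torus is due to Lohkamp, \cite{Loh99}. Our basic identity takes over the role which the Geroch monotonicity and the level set formulas play in dimension three, \cite{HI01,Ste22,AMO24}.

\subsection{The main results}
\begin{maintheorem}[Rigidity of small spherical domains]\label{Main}
For every $n\ge3$, there is a constant $\delta_n>0$ such that the following holds. Let $\Omega_0$ be a compact domain of the unit sphere $\Sph^n$ with smooth connected boundary which is contained in a closed geodesic ball of radius $\delta_n$. Let $(\Omega,g)$ be a compact connected Riemannian $n$-manifold with boundary such that
\begin{enumerate}[label={\normalfont(\alph*)}]
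\item the scalar curvature of $g$ is at least $n(n-1)$;
\item there is an isometry $\iota:\partial\Omega\to\partial\Omega_0$;
\item the mean curvatures of the boundaries satisfy $H\ge H_0\circ\iota$.
\end{enumerate}
Then $\iota$ extends to an isometry from $\Omega$ to $\Omega_0$.
\end{maintheorem}

The manifold $\Omega$ need not be orientable, and $\delta_n$ does not depend on its volume, diameter, or curvature. For round boundaries, we get a positive mass theorem.

\begin{maintheorem}[Positive mass for a positive cosmological constant]\label{Mass}
Let $(\Omega,g)$ be a compact connected Riemannian $n$-manifold with scalar curvature at least $n(n-1)$. Assume that $\partial\Omega$ is a round sphere of radius $\varrho\le\sin\delta_n$ with constant mean curvature $H\ge0$. Then its de Sitter Hawking mass
\[ \mathfrak m:=\frac{\varrho^{n-2}}2\Big(1-\varrho^2-\frac{\varrho^2H^2}{(n-1)^2}\Big) \]
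is non-negative. It vanishes if and only if $\Omega$ is a geodesic ball of $\Sph^n$.
\end{maintheorem}

\begin{remark}
The number $\mathfrak m$ is the mass of the Schwarzschild-de Sitter metric with the same boundary data. Neither theorem is true without a restriction on the size, see \cite{BMN11} and \cite[Sect.~4]{McC23}. We do not determine the largest possible~$\delta_n$.
\end{remark}

In particular, the Brendle-Marques-Neves metrics cannot be localized.

\begin{corollary}[No small counterexamples]\label{NoSmall}
Let a closed connected Riemannian $n$-manifold have scalar curvature at least $n(n-1)$ and contain an isometric copy of the complement of an open ball of radius $\delta_n$ in $\Sph^n$. Then it is isometric to $\Sph^n$.
\end{corollary}

\section{Structure of the paper}
Section~\ref{Notation} contains the notation, the definition of the flux radius, and the results we quote. In Section~\ref{Stretching}, we stretch the lapse function and derive the identity on which the proof rests. In Section~\ref{Graphs}, we construct the minimal graphs and estimate them away from the unknown region. We outline and then carry out the proof of Theorem~\ref{Main} in Section~\ref{ProofMain}, and we deduce Theorem~\ref{Mass} and Corollary~\ref{NoSmall} in Section~\ref{Application}. The computations for the round sphere are collected in Appendix~\ref{Model}.

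\section{Assumptions and notation}\label{Notation}
\begin{notation}[Metrics and constants]
All manifolds and metrics are smooth unless stated otherwise, $n\ge3$, and
\[ m:=n-1,\qquad \alpha:=\frac{4m}{n-2}. \]
We write $R$, $\Div$, and $\mu$ for the scalar curvature, divergence, and volume measure of $g$. The corresponding quantities of metrics $\tilde g$ and $\hat g$ carry a tilde and a hat, respectively. The mean curvature is the divergence of the unit normal, so it is positive for the boundary of a Euclidean ball. Constants $C$ may change from line to line. They depend only on $n$ and on the quantities listed in their index.
\end{notation}

\begin{notation}[Level sets]
For a smooth function $f$ on $(M,g)$, we set
\[ X:=\frac{\nabla f}{\sqrt{1+|\nabla f|^2}}, \]
so the graph of $f$ is minimal if and only if $\Div X=0$. On $\{\nabla f\ne0\}$, the level sets $\Sigma$ of $f$ form a foliation with lapse function $N:=|\nabla f|^{-1}$ and unit normal $\nu:=N\nabla f$. We denote their second fundamental form, its trace, and its trace-free part by $A$, $h$, and $\mathring A$. A prime denotes the derivative in direction $\nu$, and $\nabla^\top$ denotes the gradient along the level sets.
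\end{notation}

\begin{definition}[Flux radius]
Let $\rho_*\in(0,\frac12)$ be the dimensional constant fixed in Lemma~\ref{Profile} below. The \emph{flux radius} of $f$ is
\[ \rho:=\rho_*\,|X|^{-1/m}\in(\rho_*,\infty]. \]
Where $\rho<1$, we write $\rho=\sin t$ with $t\in(0,\frac\pi2)$. On $\{\nabla f\neq0\}$, we set
\begin{equation}\label{defect}
 \xi:=(\log\rho)',\qquad e:=h-m\xi=\frac{\Div X}{|X|}.
\end{equation}
\end{definition}

\begin{remark}[The spherical catenoid]\label{Catenoid}
Let $r$ be the distance to a point $z\in\Sph^n$. On $\{\arcsin\rho_*<r<\frac\pi2\}$, there is a function $f_0=f_0(r)$ whose field $X$ is
\[ X_0=\Big(\frac{\rho_*}{\sin r}\Big)^m\nabla r. \]
It satisfies $\Div X_0=0$, $t=r$, $\nu=\nabla r$, and $\mathring A=0$. Thus, the flux radius of $f_0$ is the radius of its round level sets.
\end{remark}

Besides standard elliptic theory, we use the following three results.

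\begin{theorem}[Connected sums with a torus]\label{Torus}
If $Y$ is a closed $n$-manifold, then $\mathbb T^n\#Y$ carries no metric of positive scalar curvature.
\end{theorem}
For orientable $Y$, this is due to Schoen-Yau if $n\le7$, \cite{SY79}, and to Gromov-Lawson if $Y$ is spin, \cite{GL80}. For the general case, see \cite{SY22} or, for a different proof, \cite[Thm~A]{BZ26}. If $Y$ is not orientable, the orientation cover of $\mathbb T^n\#Y$ is again a connected sum with a torus.

\begin{theorem}[{Smoothing a corner, \cite[Prop.~3.1]{Mia02}}]\label{Corner}
Let $(M,g)$ be obtained by gluing two Riemannian manifolds isometrically along a compact boundary $\Gamma$, using their normal collars. Assume that the sum of the two outer mean curvatures of $\Gamma$ is non-negative. Then there are smooth metrics $g_j$ converging uniformly to $g$ which are equal to $g$ outside of the $\frac1j$-neighborhood of $\Gamma$ and whose scalar curvatures are bounded from below near $\Gamma$ independently of $j$.
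\end{theorem}
The metrics in \cite{Mia02} are stated to be $C^2$. A further mollification within the collar makes them smooth.

\begin{theorem}[{Interior estimates, \cite[Thm~1.1]{Spr07}}]\label{Interior}
Let $K$ be a compact subset of a Riemannian manifold $U$ without boundary. The solutions of $\Div X=0$ on $U$ with $|f|\le1$ are uniformly bounded in $C^1(K)$ and hence in every $C^l(K)$.
\end{theorem}

\section{Stretching the lapse function}\label{Stretching}
\begin{lemma}[Scalar curvature of a stretched metric]\label{Scalar}
Let $f$ have no critical points, let $v>0$ be smooth, and set $V:=\nabla^\top\log v$. The metric
\begin{equation}\label{stretched}
 \tilde g:=g+(v^{-2}-1)\,\nu^\flat\otimes\nu^\flat
\end{equation}
satisfies $\mathrm d\tilde\mu=v^{-1}\mathrm d\mu$ and
\begin{align*}
 \tilde R={}&R+2\Div\big(V+(1-v^2)h\nu\big)+2\langle V,\nabla\log N\rangle-2|V|^2\\
 &+2vv'h+(1-v^2)\Big(|\mathring A|^2-\frac{n-2}mh^2\Big).
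\end{align*}
\end{lemma}
\begin{proof}
The Gau\ss\ equation and $h'=-N^{-1}\Delta_\Sigma N-|A|^2-\Ric(\nu,\nu)$ give
\[ R=R_\Sigma-2N^{-1}\Delta_\Sigma N-2h'-h^2-|A|^2. \]
The metrics of the level sets do not change, while $\tilde N=N/v$, $\tilde\nu=v\nu$, and $\tilde A=vA$. Hence,
\begin{equation}\label{difference}
 \tilde R-R=2\Big(\frac{\Delta_\Sigma N}N-\frac{\Delta_\Sigma\tilde N}{\tilde N}\Big)+2h'-2v(vh)'+(1-v^2)(h^2+|A|^2).
\end{equation}
As $\Div V=\Div_\Sigma V+\langle V,\nabla\log N\rangle$, we have
\[ \frac{\Delta_\Sigma N}N-\frac{\Delta_\Sigma\tilde N}{\tilde N}=\Div V+\langle V,\nabla\log N\rangle-|V|^2. \]
Furthermore, $h'-v(vh)'=\Div((1-v^2)h\nu)+vv'h-(1-v^2)h^2$. Inserting both identities and $|A|^2=|\mathring A|^2+h^2/m$ proves the claim.
\end{proof}

\begin{remark}[The hyperbolic setting]
If the leaves have constant mean curvature and $(vh)^2=h^2-m^2$, then \eqref{difference} reads $\tilde R=R+nm+(1-v^2)|\mathring A|^2$. For $n=3$, this is Nerz's formula. The spherical analog $(vh)^2=h^2+m^2$ gives $\tilde R=R-nm-(v^2-1)|\mathring A|^2$ with $v>1$, so the last term has the wrong sign. The function $\beta$ below is introduced to achieve $v<1$.
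\end{remark}

We choose $v$ as a function of the flux radius and use a second function $p$ of the flux radius to split off a divergence. With a dot denoting $\rho\frac{\mathrm d}{\mathrm d\rho}$, we associate to such a pair the functions $k:=\dot v/v$ and
\begin{gather*}
 a:=2k-(n-2)\Big(\frac1{v^2}-1\Big),\qquad b:=\dot p+\Big(1-k+\frac{n-2}{v^2}\Big)p,\\
 c:=n-(n-2)\frac{p^2}{v^2},\qquad q(\xi):=a\xi^2-2b\xi+c.
\end{gather*}
The pair adapted to the round sphere is given, for $\rho=\sin t$, by
\[ \beta:=2^{-n}\rho^{2-n},\qquad v_0:=\frac{1-\beta}{\cos t},\qquad p_0:=\frac{v_0-\cos t}{\sin t}. \]
We denote its associated functions by $k_0$, $a_0$, $b_0$, and $c_0$, and we set
\[ \phi_0:=\sqrt{1-\beta},\qquad y_0:=\frac\beta{v_0\sin t}. \]

\begin{lemma}[Choice of the stretching factor]\label{Profile}
There are a constant $\rho_*\in(0,\frac12)$, a compact interval $J\subset(\rho_*,1)$ containing $\frac12$ in its interior, and smooth functions $v>0$ and $p$ on $[\rho_*,\infty)$ with the following properties:
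\begin{enumerate}[label={\normalfont(P-\arabic*)}]
\item\label{P1} $\frac12\le v^2\le1$, $0\le k\le m$, $1-v^2\le Ca$, and $(v,p)=(1,0)$ for large $\rho$;
\item\label{P2} on $J$, we have $(v,p)=(v_0,p_0)$, $v<1$, and $k>0$;
\item\label{P3} $0<c\le n$ and $b^2\le ac$, and if $\rho\notin J$, then $q(\xi)>0$ for every $\xi\in\R$.
\end{enumerate}
\end{lemma}
\begin{proof}
At $\rho=\frac12$, we have $\beta=\frac14$, $v_0^2=\frac34$, $p_0=0$, and $c_0=n$. By Lemma~\ref{Identities}, also $k_0=\frac m3$, $a_0=\frac n3$, and $\dot p_0=b_0=\frac n{\sqrt3}$ there. We choose an interval $I=(\rho_*,\rho^*)$ around $\frac12$ such that
\[ \tfrac12<v_0^2<1,\qquad 0<k_0<m,\qquad a_0,b_0,c_0>0\qquad\text{on }\bar I, \]
and such that $p_0$ has the sign of $\rho-\frac12$ there.

As $v_0$ is strictly increasing on $\bar I$, we can write $k_0=K(v_0)$, where
\[ \frac{n-2}2\Big(\frac1{s^2}-1\Big)<K(s)<m. \]
The left hand side is less than $m$ whenever $s^2\ge\frac12$. By a partition of unity, we can therefore extend $K$ smoothly to $[v_0(\rho_*),1)$ such that these inequalities persist and $K(s)=\frac12(s^{-2}-1)\log^2(1-s^2)$ for $s$ close to $1$. We extend $v_0|_{\bar I}$ by solving $\dot v=vK(v)$. The solution reaches $1$ at a finite radius $\rho_1$, and $1-v^2=\exp(1/\log(\rho/\rho_1))$ shortly before. Thus, it extends smoothly by $v=1$ on $[\rho_1,\infty)$. Since $a>0$ on $[\rho_*,\rho_1)$ and $a\ge1-v^2$ near $\rho_1$, the claims on $v$ hold.

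The function $b_0/|p_0|$ is not integrable on either side of $\frac12$. Hence, there is a function $\chi\in C_c^\infty(I)$ with $|\dot\chi p_0|<b_0$ which is equal to $1$ near $\frac12$ and monotone on each side of $\frac12$. We set $p:=\chi p_0$ and $J:=\{\chi=1\}$. Outside of $I$, we have $q(\xi)=a\xi^2+n$. On $I$, we have $a=a_0$, $c\ge c_0$, and $b=\chi b_0+\dot\chi p_0$ with $-b_0<\dot\chi p_0\le0$. Therefore, $|b|\le b_0$ with equality only on $J$. As $b_0^2=a_0c_0$ by Lemma~\ref{Identities}, this proves~\ref{P3}.
\end{proof}

We fix these data for the rest of the article. For an arbitrary smooth function $f$, we define $\tilde g$ by \eqref{stretched} with $v=v(\rho)$. This metric is smooth, because it is equal to $g$ near the critical points of $f$.

\begin{proposition}[The conformal energy of the stretched metric]\label{Energy}
Let $f$ and $\phi>0$ be smooth functions on $(M,g)$. Then
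\begin{equation}\label{energy}
 \alpha|\mathrm d\phi|_{\tilde g}^2+\tilde R\phi^2-\widetilde{\Div}(\phi^2Z)=(R-nm+G+F)\,\phi^2,
\end{equation}
where, writing $\nabla\log\phi^2=Y+(n-2)y\,\nu$ with $Y\perp\nu$,
\begin{align*}
 Z:={}&2V+2\big((1-v^2)h+mp\big)\nu,\\
 G:={}&m\,q(\xi)+m(n-2)\Big(vy-\frac{(1-v^2)\xi+p}v\Big)^2+(1-v^2)|\mathring A|^2\\
 &+\frac{|Y|^2}{n-2}+|Y-V|^2+k\Big(\frac{2m}{1-|X|^2}-k\Big)|\nabla^\top\log\rho|^2,\\
 F:={}&2e\big(k\xi-(n-2)(1-v^2)(y+\xi)-mp\big)-\frac{n-2}m(1-v^2)e^2.
\end{align*}
Near the critical points of $f$, this means $Z=0$, $G=nm+\alpha|\nabla\log\phi|^2$, and $F=0$.
\end{proposition}
\begin{proof}
It suffices to consider $\{\nabla f\ne0\}$. Since $v'=vk\xi$ and $\mathrm d\tilde\mu=v^{-1}\mathrm d\mu$,
\begin{align*}
 \phi^{-2}\,\widetilde{\Div}(\phi^2Z)={}&\Div Z+\langle Z,\nabla\log(\phi^2/v)\rangle\\
 ={}&2\Div\big(V+(1-v^2)h\nu\big)+2m(ph+\dot p\xi)+2\langle V,Y-V\rangle\\
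 &+2\big((1-v^2)h+mp\big)\big((n-2)y-k\xi\big).
\end{align*}
Moreover, $\alpha|\mathrm d\log\phi|^2_{\tilde g}=\frac m{n-2}|Y|^2+m(n-2)v^2y^2$. By Lemma~\ref{Scalar}, the left hand side of \eqref{energy} is thus $(R+(1-v^2)|\mathring A|^2+\mathcal T+\mathcal N)\phi^2$ with
\begin{align*}
 \mathcal T={}&\frac{|Y|^2}{n-2}+|Y-V|^2+2\langle V,\nabla\log N\rangle-|V|^2,\\
 \mathcal N={}&m(n-2)v^2y^2-2(n-2)\big((1-v^2)h+mp\big)y\\
 &+2k\xi h-\frac{n-2}m(1-v^2)h^2-2m\big(ph+(\dot p-kp)\xi\big).
\end{align*}
We have $V=k\nabla^\top\log\rho$ and $m\nabla\log\rho=(1-|X|^2)\nabla\log N$, so $\mathcal T$ is the second line of $G$. We insert $h=m\xi+e$ in $\mathcal N$. The terms containing $e$ add up to $F$, and
\begin{align*}
 \frac{\mathcal N-F}m={}&(n-2)v^2y^2-2(n-2)\big((1-v^2)\xi+p\big)y\\
 &+\big(2k-(n-2)(1-v^2)\big)\xi^2-2\big(\dot p+(m-k)p\big)\xi.
\end{align*}
Completing the square in $y$ leaves the remainder $q(\xi)-n$, which proves the claim.
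\end{proof}

Note that $F$ vanishes wherever the graph of $f$ is minimal. At points with $\rho\in J$, we define $w>0$ and $T\ge0$ by
\[ w:=\frac\phi{\phi_0(\rho)},\qquad T^2:=|\nabla t-\nu|^2+|\mathring A|^2. \]
The function $T$ depends only on $\nabla f$ and $\nabla^2f$, and it vanishes for the catenoid $f_0$.

\begin{corollary}[Estimates of the remainders]\label{Remainders}
In the setting of Proposition~\ref{Energy}, we have
\begin{equation}\label{coercive}
 G\ge0,\qquad|\nabla\log\phi|^2\le C(1+G),
\end{equation}
and $G>0$ wherever $\rho\notin J$. Wherever $\rho\in J$, we have
\begin{gather}
 |\nabla\log w|^2+T^2\le CG,\label{gain}\\
 \big|v^{-1}\phi^2F-2^{1-n}\rho_*^{-m}w^2\Div X\big|\le Cw^2\,|\Div X|\,\big(\sqrt G+|\Div X|\big).\label{error}
\end{gather}
\end{corollary}
\begin{proof}
Every summand of $G$ is non-negative by \ref{P1} and \ref{P3}, and the first one is positive if $\rho\notin J$. From $b^2\le ac$, we get $q(\xi)\ge\frac12a\xi^2-n$. Hence, \ref{P1} gives $(1-v^2)^2\xi^2\le C(1+G)$. The second and the fourth summand now bound $y^2$ and $|Y|^2$, proving \eqref{coercive}.

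If $\rho\in J$, then $\xi=t'\cot t$, and Lemma~\ref{Identities} gives $y=y_0t'+\frac2{n-2}(\log w)'$ and
\[ q(\xi)=c\,(t'-1)^2,\qquad vy-\frac{(1-v^2)\xi+p}v=\frac{2v}{n-2}(\log w)'+\frac pv(t'-1). \]
So the first line of $G$ controls $t'-1$, $(\log w)'$, and $\mathring A$. The second line controls $Y$ and $\nabla^\top t$, and therefore $\nabla^\top\log w$. This proves \eqref{gain}. In particular, $|\xi-\cot t|+|y-y_0|\le C\sqrt G$, so \eqref{A4} implies
\[ \Big|F-\frac{2\beta e}{\sin t\cos t}\Big|\le C|e|\big(\sqrt G+|e|\big). \]
Now \eqref{error} follows from $v^{-1}\phi^2=w^2\cos t$ and $e=(\rho/\rho_*)^m\Div X$.
\end{proof}

\section{Regularity of the minimal graphs}\label{Graphs}
Fix $o\in\Sph^n$, let $d$ be the distance to $o$, and write $B_s:=\{d<s\}$. Let $z\in\Sph^n$ have distance $\frac\pi6$ from $o$, and let $f_0$ be the catenoid of Remark~\ref{Catenoid} with $f_0(o)=0$. Its flux radius at $o$ is $\frac12$. We fix $\varkappa>0$ such that $(\rho_*/\rho)^{2m}\le1-3\varkappa$ for $\rho\in J$, and we set
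\[ \gamma:=n-3+\varkappa>0. \]
Finally, we fix $\varepsilon\in(0,\frac12)$ so small that, on $\bar B_\varepsilon$, the catenoid is defined, its flux radius lies in the interior of $J$, and
\begin{equation}\label{epsilon}
 |f_0|\le\tfrac12,\qquad2\varepsilon|\nabla^2f_0|<\varkappa,\qquad(n-2+3\varkappa)\,d\cot d\ge n-2+2\varkappa.
\end{equation}
These constants depend only on $n$, and not on $o$ or $z$.

\begin{definition}[Modifications of the ball]
Let $0<\delta\le\frac\varepsilon8$. A \emph{$\delta$-modification} is a compact connected Riemannian $n$-manifold $(M,g)$ containing an isometric copy of the spherical annulus $\bar B_\varepsilon\setminus B_\delta$ such that $\partial M=\partial B_\varepsilon$. We regard $d$ and $f_0$ as functions on this annulus.
\end{definition}

\begin{lemma}[Existence of the minimal graph]\label{Existence}
On every $\delta$-modification, there is a smooth function $f$ with $\Div X=0$, $|f|\le\frac12$, and $f=f_0$ on $\partial M$.
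\end{lemma}
\begin{proof}
The argument is standard, but we include it because we have no curvature assumption. By the continuity method, \cite[Ch.~13 and~17]{GT01}, it suffices to bound the solutions with boundary values $\tau f_0$, $\tau\in[0,1]$, in $C^1$. The bound may depend on $M$. The maximum principle gives $|f|\le\frac12$.

The equation is equivalent to $\Delta f-\nabla^2f(X,X)=0$. For the function $\tau f_0+K(\varepsilon-d)$ on $\{\frac\varepsilon2\le d\le\varepsilon\}$, the left hand side is at most $C-K(m-1)\cot\varepsilon$. Thus, $\tau f_0\pm K(\varepsilon-d)$ are barriers for large $K$, and they bound $|\nabla f|$ on $\partial M$.

On the graph of $f$ in $M\times\R$, the function $\Theta:=(1+|\nabla f|^2)^{-1/2}$ is a Jacobi field and $f$ is harmonic. With the Laplacian of the graph, we thus have $\Delta\Theta\le-\Ric(X,X)\Theta$ and $\Delta\exp(Kf)=K^2|X|^2\exp(Kf)$. If $K^2>\sup|\Ric|$, then $X=0$, i.e.\ $\Theta=1$, at every interior minimum of $\Theta\exp(-Kf)$. This bounds $|\nabla f|$ on $M$.
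\end{proof}

For this solution, we set
\[ u:=f-f_0,\qquad\omega(s):=\max_{\{d=s\}}|u|\qquad\forall\,s\in[\delta,\varepsilon]. \]
Subtracting the equations of $f$ and $f_0$ gives
\begin{equation}\label{linear}
 Lu:=\Delta u-\nabla^2u(X,X)=\nabla^2f_0(X+X_0,X-X_0)=\langle W,\nabla u\rangle,
\end{equation}
where $W$ depends smoothly on the point and on $\nabla f$. As $X$ is a $1$-Lipschitz function of $\nabla f$, \eqref{epsilon} gives $|W|<\varkappa/\varepsilon$.

\begin{lemma}[Decay towards the catenoid]\label{Decay}
The function $s^\gamma\omega(s)$ is non-increasing on $[\delta,\varepsilon]$. In particular, $\omega(s)\le(\delta/s)^\gamma$.
\end{lemma}
\begin{proof}
We know $\omega(\varepsilon)=0$ and $\omega\le1$. Thus, it suffices to exclude a positive local maximum $K$ of $\pm d^\gamma u$ in $\{\delta<d<\varepsilon\}$. At such a point, $\nabla u$ is a multiple of $\nabla d$ with $|\nabla u|=K\gamma d^{-\gamma-1}$. So $\nabla f$ and $\nabla f_0$ have the same component orthogonal to $\nabla d$, and the corresponding component of $X$ satisfies $|X^\perp|^2\le|X_0|^2\le1-3\varkappa$. Using \eqref{epsilon} and $\gamma+1=n-2+\varkappa$, we get
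\begin{align*}
 \pm Lu\le K\,L(d^{-\gamma})
 &=K\gamma d^{-\gamma-2}\Big((\gamma+1)\big(1-\langle X,\nabla d\rangle^2\big)-\big(m-|X^\perp|^2\big)\,d\cot d\Big)\\
 &\le-\frac\varkappa d|\nabla u|.
\end{align*}
This contradicts \eqref{linear}.
\end{proof}

By Theorem~\ref{Interior}, the coefficients of \eqref{linear} satisfy interior $C^1$-bounds which do not depend on $M$. Schauder estimates and Lemma~\ref{Decay} therefore imply
\begin{equation}\label{schauder}
 \|u\|_{C^2(\{2s\le d\le3\varepsilon/4\})}\le C_s\,\omega(s)\le C_s\Big(\frac\delta s\Big)^\gamma\qquad\forall\,s\in\big[\delta,\tfrac\varepsilon4\big].
\end{equation}
Next, we show that $u$ is much smaller far from $o$ than $T$ is close to $o$.

\begin{lemma}[Control of the graph by its Hessian]\label{Hessian}
There are constants $\eta_0\in(0,\frac\varepsilon{16})$ and $C$, depending only on $n$, such that the following holds. If $2\delta\le\eta\le\eta_0$ and the flux radius of $f$ lies in $J$ on $\Ann_\eta:=\{\frac\eta2\le d\le4\eta\}$, then
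\begin{equation}\label{hessian}
 \omega(\eta)^2\le C\eta^{4-n}\int_{\Ann_\eta}T^2\dd\mu,\qquad\omega\big(\tfrac\varepsilon4\big)^2\le C\eta^{n-2}\int_{\Ann_\eta}T^2\dd\mu.
\end{equation}
\end{lemma}
\begin{proof}
Where $\rho\in J$, we have $|\nabla f|=S(t)$ for a fixed smooth function $S$. Hence, $\nabla^2f(\nu,\cdot)=\frac{\mathrm dS}{\mathrm dt}\,\mathrm dt$. The tangential part of $\nabla^2f$ is $S(t)A$, and $h=mt'\cot t$ by \eqref{defect}. It follows that
\begin{equation}\label{ode}
 |\nabla^2f-\mathcal B(\nabla f)|\le CT,\qquad\mathcal B(\nabla f):=\frac{\mathrm dS}{\mathrm dt}\,\nu^\flat\otimes\nu^\flat+S\cot t\,(g-\nu^\flat\otimes\nu^\flat).
\end{equation}
Here, $\mathcal B$ is a smooth function of $\nabla f$ alone, and $\nabla f$ ranges over a fixed compact set. As $\nabla^2f_0=\mathcal B(\nabla f_0)$, we conclude $|\nabla^2u|\le CT+C|\nabla u|$.

We now view $u$ and $T$ as functions on $\{\frac12\le|x|\le4\}\subset\R^n$ by means of $x\mapsto\exp_o(\eta x)$, and we take norms there. Then $|\partial^2u|\le C\eta^2T+C\eta|\partial u|$. By the Poincar\'e inequality, there is an affine function $\ell$ with $\|u-\ell\|_{H^2}\le C\|\partial^2u\|_{L^2}$. For small $\eta_0$, this implies
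\[ \|u-\ell\|_{H^2}\le CQ,\qquad Q:=\eta^2\|T\|_{L^2}+\eta|\partial\ell|. \]
The equation \eqref{linear} is uniformly elliptic, since $|X|^2\le1-3\varkappa$, and its first order coefficients are bounded by $C\eta$ in these coordinates. So $u-\ell$ solves it up to an error bounded by $C\eta|\partial\ell|$. The local maximum principle, \cite[Thm~9.20]{GT01}, gives $|u-\ell|\le CQ$ on $\{1\le|x|\le2\}$. As $|\ell|$ is convex, Lemma~\ref{Decay} yields
\[ \omega(\eta)\le\max_{|x|=1}|\ell|+CQ\le\max_{|x|=2}|\ell|+CQ\le2^{-\gamma}\omega(\eta)+CQ. \]
Therefore, $\omega(\eta)\le CQ$ and $|\partial\ell|\le\max_{|x|=1}|\ell|\le CQ$. For small $\eta_0$, the latter gives $Q\le2\eta^2\|T\|_{L^2}$. Scaling back proves the first inequality. The second one follows from $\omega(\frac\varepsilon4)\le C\eta^\gamma\omega(\eta)$ and $2\gamma+4-n\ge n-2$.
\end{proof}

\section{Proof of Theorem \ref{Main}}\label{ProofMain}
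We outline the five steps before giving the details.

\step{Overview of the first three steps}
These concern an arbitrary $\delta$-modification. We first cut off the minimal graph so that it is equal to the catenoid near the boundary. The stretched metric is then conformally flat there, so we can attach a torus. Theorem~\ref{Torus} and Proposition~\ref{Energy} give a function $\phi$ for which the integral of $(R-nm+G+F)\phi^2$ is non-positive. The error $F$ is caused by the cut-off only. Its linear part integrates to zero, and Lemma~\ref{Hessian} makes its quadratic part smaller than the contribution of $G$. No estimate in the unknown region is needed, because $G\ge0$ holds there pointwise.

\step{Overview of the last two steps}
We glue $\Omega$ into the sphere, smooth the corner, and obtain $G\equiv0$ in the limit. This forces $\cos t$ to solve Obata's equation, \cite{Oba62}. Varying the center $z$ of the catenoid gives $n+1$ such functions, and these are the components of the isometry.

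\begin{proof}[Proof of Theorem~\ref{Main}]
Let $\eta\le\eta_0$ and $\delta\le\frac\eta4$ be constants which we fix in the third step. Let $(M,g)$ be a $\delta$-modification, and let $f$ be as in Lemma~\ref{Existence}.

\step{Cutting off the minimal graph}
Let $\zeta$ be a fixed smooth function of $d$ with $\zeta=1$ for $d\le\frac\varepsilon2$ and $\zeta=0$ for $d\ge\frac{3\varepsilon}4$. We define $\bar f:=f_0+\zeta u$ on $\{d\ge\frac\varepsilon2\}$ and $\bar f:=f$ on the rest of $M$. From now on, $X$, $\rho$, $\tilde g$, $T$, $G$, and $F$ refer to $\bar f$. We set
\[ \Ann:=\{\tfrac\varepsilon2\le d\le\tfrac{3\varepsilon}4\},\qquad D_\eta:=\{\tfrac\eta2\le d\le\tfrac{3\varepsilon}4\},\qquad\sigma:=\omega(\tfrac\varepsilon4). \]
By \eqref{schauder} with $s=\frac\eta4$, we have $\rho\in J$ on $D_\eta$ if $\delta$ is small in terms of $\eta$, and
\begin{equation}\label{small}
 \sigma+\sup_{\Ann_\eta}T\le C_\eta\,\delta^\gamma.
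\end{equation}
The function $\Div X$ is supported in $\Ann$. Its integral is the flux of $X_0$ through $\partial B_\varepsilon$, which vanishes as $\Div X_0=0$ on $B_\varepsilon$. Together with \eqref{schauder} for $s=\frac\varepsilon4$, this gives
\begin{equation}\label{flux}
 \int_\Ann\Div X\dd\mu=0,\qquad|\Div X|\le C\sigma.
\end{equation}

\step{Replacing the spherical collar}
Let $\phi_1>0$ be a smooth function on $M$ which is equal to $\phi_0(\sin r)$ near $\partial M$, and set $\hat g:=\phi_1^{4/(n-2)}\tilde g$. By Lemma~\ref{Identities}, a collar of $\partial M$ in $(M,\hat g)$ is isometric to the inner collar of a Euclidean domain which is diffeomorphic to $\bar B_\varepsilon$. We embed this domain in a large flat torus and replace it by $(M,\hat g)$. By Theorem~\ref{Torus}, the first eigenvalue of the conformal Laplacian of the resulting closed manifold is non-positive. Let $\hat\phi>0$ be a first eigenfunction. Dropping the flat part, we get
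\[ \int_M\big(\alpha|\mathrm d\hat\phi|_{\hat g}^2+\hat R\hat\phi^2\big)\dd\hat\mu\le0. \]
For $\phi:=\phi_1\hat\phi$, the conformal transformation law turns this into
\[ \int_M\Big(\alpha|\mathrm d\phi|_{\tilde g}^2+\tilde R\phi^2-\widetilde{\Div}\big(\alpha\phi^2\,\tilde\nabla\log\phi_1\big)\Big)\dd\tilde\mu\le0. \]
Near $\partial M$, we have $\bar f=f_0$, so \eqref{A1} and \eqref{A3} give $Z=2mv_0^2y_0\,\nu=\alpha\tilde\nabla\log\phi_1$. Hence, the divergence theorem and Proposition~\ref{Energy} imply
\begin{equation}\label{first}
 \int_M(R-nm+G+F)\,\phi^2\dd\tilde\mu\le0.
\end{equation}

\step{Absorbing the error}
Set $\mathcal G:=\int_MG\phi^2\dd\tilde\mu$. By \eqref{gain}, we know
\begin{equation}\label{total}
 \int_{D_\eta}\big(|\nabla w|^2+w^2T^2+w^2G\big)\dd\mu\le C\mathcal G.
\end{equation}
By \eqref{flux} and the $L^1$-Poincar\'e inequality for $w^2$ on $\Ann$,
\[ \Big|\int_\Ann w^2\Div X\dd\mu\Big|\le C\sigma\int_\Ann w|\nabla w|\dd\mu. \]
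As $F$ is supported in $\Ann$, the estimates \eqref{error} and \eqref{total} give
\begin{equation}\label{Fbound}
 \Big|\int_MF\phi^2\dd\tilde\mu\Big|\le\frac14\mathcal G+C\sigma^2\int_\Ann w^2\dd\mu\le\Big(\frac14+C\sigma^2\Big)\mathcal G+C\sigma^2\bar w^2,
\end{equation}
where $\bar w$ is the mean value of $w$ on $\Ann$. The Poincar\'e inequality on $D_\eta$ gives $\int_{D_\eta}(w-\bar w)^2\dd\mu\le C_\eta\mathcal G$. Using \eqref{hessian}, \eqref{small}, and \eqref{total}, we get
\[ \sigma^2\bar w^2\le C\eta^{n-2}\int_{\Ann_\eta}\big(w^2+(w-\bar w)^2\big)T^2\dd\mu\le\big(C\eta^{n-2}+C_\eta\delta^{2\gamma}\big)\mathcal G. \]
So the right hand side of \eqref{Fbound} is at most $(\frac14+C\eta^{n-2}+C_\eta\delta^{2\gamma})\mathcal G$. We fix first $\eta$ and then $\delta$, both depending only on $n$, such that this is at most $\frac12\mathcal G$. By \eqref{first}, every $\delta$-modification carries a smooth function $\phi>0$ with
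\begin{equation}\label{main}
 \int_M\Big(R-nm+\frac G2\Big)\phi^2\dd\tilde\mu\le0.
\end{equation}

\step{Taking the limit}
We set $\delta_n:=\frac\delta2$. Let $\Omega_0\subset\bar B_{\delta_n}$ and $\Omega$ be as in the theorem, and let $(M,g)$ be obtained from $\bar B_\varepsilon$ by replacing $\Omega_0$ with $\Omega$ along $\iota$. Denote the corner by $\Gamma$, and let $g_j$ be as in Theorem~\ref{Corner}. For large $j$, $(M,g_j)$ is a $\delta$-modification. We mark the corresponding quantities with an index $j$ and normalize $\int\phi_j^2\dd\mu=1$.

The scalar curvatures $R_j$ are uniformly bounded from below and $\frac12\le v^2\le1$. Hence, \eqref{main} and \eqref{coercive} bound $\phi_j$ in $H^1(M)$. Along a subsequence, $\phi_j$ converges weakly in $H^1$ and strongly in $L^2$ to a function $\phi\ge0$ with $\int\phi^2\dd\mu=1$. Since $R_j\ge nm$ outside of the $\frac1j$-neighborhood of $\Gamma$, \eqref{main} now implies
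\begin{equation}\label{vanish}
 \int_MG_j\phi_j^2\dd\tilde\mu_j\longrightarrow0.
\end{equation}
By Theorem~\ref{Interior}, we can assume that $f_j\to f$ smoothly on compact subsets of $M\setminus(\Gamma\cup\partial M)$. Then $\bar f_j\to\bar f$ smoothly on compact subsets of $M\setminus\Gamma$.

The expression $G\phi^2$ is a non-negative quadratic form in $(\phi,\mathrm d\phi)$ whose coefficients depend continuously on the first two derivatives of $\bar f$. By weak lower semicontinuity and \eqref{vanish}, it vanishes almost everywhere for the limit. Thus, \eqref{coercive} gives $|\nabla\phi|\le C\phi$ almost everywhere. The functions $\log(\phi+s)$, $s>0$, are therefore uniformly Lipschitz on the connected manifold $M$, which proves $\phi>0$. So $G=0$ almost everywhere, and Corollary~\ref{Remainders} and continuity give
\begin{equation}\label{equality}
 \rho\in J,\qquad T=0\qquad\text{on }M\setminus\Gamma.
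\end{equation}

Let $E:=B_{\varepsilon/2}\setminus\Omega_0$. This set is connected, because $\partial\Omega_0$ is. On $E$ and in the interior of $\Omega$, we have $\bar f=f$, and \eqref{ode} reads $\nabla^2f=\mathcal B(\nabla f)$. As $\nabla f$ is bounded, all derivatives of $f$ are bounded. So $f$ extends smoothly to $\Gamma$ from each side. Passing to the limit in \eqref{hessian} and Lemma~\ref{Decay} shows $f=f_0$ on $\{\eta\le d<\varepsilon\}$. Along curves in $E$, the gradients of $f$ and $f_0$ solve the same ordinary differential equation. Hence, $f=f_0$ on $E$.

We claim that $f$ and $\nabla f$ are continuous across $\Gamma$. Let $\mathbf n$ be a unit normal of $\Gamma$ and $[f]$ be the jump of $f$ in its direction. By dominated convergence, $\Div X=0$ holds weakly near $\Gamma$, so $\langle X,\mathbf n\rangle$ is continuous. For a test function $\vartheta\ge0$ supported near $\Gamma$, we have
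\begin{align*}
 \int\vartheta\,(|\nabla f_j|-1)\dd\mu_j&\le\int\vartheta\,\langle X_j,\nabla f_j\rangle\dd\mu_j=-\int f_j\,\langle X_j,\nabla\vartheta\rangle\dd\mu_j\\
 &\longrightarrow\int_{M\setminus\Gamma}\vartheta\,\langle X,\nabla f\rangle\dd\mu+\int_\Gamma\vartheta\,[f]\,\langle X,\mathbf n\rangle.
\end{align*}
We use the lower semicontinuity of the total variation on the left and then concentrate $\vartheta$ at $\Gamma$. This gives $|[f]|\le[f]\langle X,\mathbf n\rangle$. Since $|X|^2\le1-3\varkappa$, we conclude $[f]=0$. So the gradient of $f$ along $\Gamma$ is the same on both sides. For a fixed value of it, $\langle X,\mathbf n\rangle$ is strictly increasing in $\partial_{\mathbf n}f$. Hence, the normal derivatives agree, too.

\step{Constructing the isometry}
On $\Omega$, \eqref{equality} and \eqref{defect} give $\nabla t=\nu$, $\mathring A=0$, and $h=m\cot t$. Thus, $\nabla^2t=\cot t\,(g-\mathrm dt^2)$, and $P:=\cos t$ satisfies
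\[ \nabla^2P=-Pg. \]
Both $P$ and $\nabla P=-\sin t\,\nu$ are determined by $\nabla f$. By the last step, they agree along $\Gamma$ with the value and the gradient of the function $\cos r=\langle z,\cdot\rangle$ on $\Sph^n\subset\R^{n+1}$.

None of the constants depends on $z$. We choose a basis $z_0,\dots,z_n$ of $\R^{n+1}$ consisting of points of $\Sph^n$ at distance $\frac\pi6$ from $o$. Let $P_0,\dots,P_n$ be the corresponding functions, and define $\Psi:\Omega\to\R^{n+1}$ by $\langle\Psi,z_i\rangle=P_i$. The functions $P_iP_l+\langle\nabla P_i,\nabla P_l\rangle$ have vanishing gradient, and they are equal to $\langle z_i,z_l\rangle$ on $\Gamma$. Therefore, for every orthonormal frame $(E_1,\dots,E_n)$ of $\Omega$, the matrix $O$ with columns $\Psi,\mathrm d\Psi(E_1),\dots,\mathrm d\Psi(E_n)$ satisfies $OO^{\mathsf T}=\mathrm{id}$. This means that $\Psi$ is a local isometry to $\Sph^n$.

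On the boundary, $\Psi$ is equal to $\iota$ and maps the outer normal of $\Omega$ to that of $\Omega_0$. Extending it by the identity, we get a local homeomorphism from the closed connected manifold $\Omega\cup(\Sph^n\setminus\Omega_0)$ to $\Sph^n$. This is a covering map and hence bijective. So $\Psi$ is an isometry from $\Omega$ to $\Omega_0$.
\end{proof}

\begin{remark}[The role of the smallness]
The results of Section~\ref{Stretching} hold on every Riemannian manifold. The size of $\Omega_0$ enters only where the minimal graph is matched with the catenoid, i.e.\ in the choice of $\varepsilon$, $\eta$, and $\delta$.
\end{remark}

\section{The mass of small round bodies}\label{Application}
Both applications follow by taking $\Omega_0$ to be a geodesic ball.

\begin{proof}[Proof of Theorem~\ref{Mass}]
Write $\varrho=\sin s$ with $0<s\le\delta_n$. Then $\partial\Omega$ is isometric to $\partial B_s$, whose mean curvature is $m\cot s$, and
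\[ \mathfrak m=\frac{\varrho^n}{2m^2}\big(m^2\cot^2s-H^2\big). \]
If $\mathfrak m\le0$, then $H\ge m\cot s$. By Theorem~\ref{Main}, $\Omega$ is then isometric to $\bar B_s$, and $\mathfrak m=0$. Conversely, the formula shows that $\mathfrak m$ vanishes for geodesic balls.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{NoSmall}]
Let $\Omega$ be the closure of the complement of the given copy. It is connected, and its boundary has the metric and the mean curvature of $\partial B_{\delta_n}$. By Theorem~\ref{Main}, the given isometry extends across $\Omega$.
\end{proof}

\appendix
\section{Stretching the round sphere}\label{Model}
Here, we verify the identities for the functions $\beta$, $v_0$, $p_0$, $\phi_0$, and $y_0$ of Section~\ref{Stretching}.

\begin{lemma}[The model identities]\label{Identities}
For every $t\in(0,\frac\pi2)$ with $\beta<1$, we have
\begin{gather}
 \frac{\mathrm d}{\mathrm dt}\log\phi_0^2=(n-2)y_0,\qquad k_0\cot t=\tan t+(n-2)y_0,\label{A1}\\
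 a_0=c_0\tan^2t,\qquad b_0=c_0\tan t,\label{A2}\\
 (1-v_0^2)\cot t+p_0=v_0^2y_0,\label{A3}\\
 k_0\cot t-(n-2)(1-v_0^2)(y_0+\cot t)-mp_0=\frac\beta{\sin t\cos t}.\label{A4}
\end{gather}
Furthermore, $s:=\phi_0^{2/(n-2)}\sin t$ is strictly increasing in $t$, and
\[ \phi_0^{\frac4{n-2}}\big(v_0^{-2}\,\mathrm dt^2+\sin^2t\;g_{\Sph^{n-1}}\big)=\mathrm ds^2+s^2g_{\Sph^{n-1}}. \]
\end{lemma}
\begin{proof}
We have $\frac{\mathrm d\beta}{\mathrm dt}=-(n-2)\beta\cot t$ and $\phi_0^2=1-\beta=v_0\cos t$, and the dot is $\tan t\,\frac{\mathrm d}{\mathrm dt}$. This gives \eqref{A1}. Both sides of \eqref{A3} are equal to $v_0(1-v_0\cos t)/\sin t$.

Differentiating $p_0\sin t=v_0-\cos t$ gives $\dot p_0+p_0=k_0v_0/\sin t+\tan t$. Hence,
\[ b_0=\tan t+k_0\cot t+(n-2)\frac{p_0}{v_0^2}. \]
Inserting \eqref{A1}, $\beta=1-v_0\cos t$, and the definition of $p_0$, we find that each of $a_0$, $b_0\tan t$, and $c_0\tan^2t$ is equal to
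\[ 2\tan^2t+(n-2)\Big(\frac2{v_0\cos t}-1-\frac1{v_0^2}\Big). \]
This proves \eqref{A2}. Next, $y_0+\cot t=(v_0\sin t)^{-1}$ implies $y_0-(1-v_0^2)(y_0+\cot t)=p_0$. By \eqref{A1}, the left hand side of \eqref{A4} is therefore
\[ \tan t+(n-2)p_0-mp_0=\tan t-p_0=\frac{1-v_0\cos t}{\sin t\cos t}. \]
Finally, $\frac{\mathrm d}{\mathrm dt}\log s=y_0+\cot t=(v_0\sin t)^{-1}$, which is the last claim.
\end{proof}

\end{document}
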